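\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\U}{\mathcal U}
\newcommand{\NN}{\mathcal N}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wind}{\operatorname{wind}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Exact zero count, H\"older exponent, localization]{An exact zero count for Avila's acceleration, the optimal H\"older exponent, and localization at a fixed frequency}
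\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Han and Schlag showed that, for strongly Diophantine frequencies and positive Lyapunov exponent, the $n$-th Dirichlet determinant of an analytic quasi-periodic Schr\"odinger operator has $2\kappa n+O(n^{1-\gamma})$ zeros near the real phases, where $\kappa$ is Avila's acceleration. We give an exact formula for this number, valid for every irrational frequency and also at critical energies. We then prove two results for every Diophantine frequency in the regime of positive Lyapunov exponent. First, the integrated density of states is H\"older continuous with the optimal exponent $1/(2\kappa)$, as conjectured by You. Second, Anderson localization holds for almost every phase, with no restriction on the acceleration, the symmetry or the size of the potential.
\end{abstract}

\maketitle

\section{Introduction}

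Let $f$ be real-valued on $\T=\R/\Z$ and holomorphic in the strip $|\Im z|<\eta$. For an irrational frequency $\alpha$ consider the operator
\begin{equation}\label{eq:H}
(H(z)\psi)_m=\psi_{m+1}+\psi_{m-1}+f(z+m\alpha)\psi_m
\end{equation}
on $\ell^2(\Z)$. It is self-adjoint when the phase $z=\theta$ is real. Our subject is the set of complex phases at which the Dirichlet determinant
\[
D_n(z,E)=\det\bigl(E-H(z)|_{[0,n-1]}\bigr)
\]
vanishes, and what this set says about the spectrum.

Let $L(E,y)$ be the Lyapunov exponent on the line $\Im z=y$. By Avila's global theory \cite{Av}, it is convex and piecewise affine in $y$, and the \emph{acceleration} $\kappa(E,y)=\frac1{2\pi}\partial_y^+L(E,y)$ is an integer. We write $L(E)=L(E,0)$ and $\kappa(E)=\kappa(E,0)$. We call $y$ a \emph{corner} if $L(E,\cdot)$ is not affine near $y$. Let
\[
N_n(E,\varepsilon)=\#\{z\in\C/\Z:\ |\Im z|\le\varepsilon,\ D_n(z,E)=0\},
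\]
where zeros are counted with multiplicity.

The main theorem of Han and Schlag \cite{HS1} states that $N_n(E,\varepsilon)=2\kappa(E)n+O(n^{1-\gamma})$ for small $\varepsilon$. It assumes that $L(E)>0$ and that $\|k\alpha\|\ge ck^{-1}(\log k)^{-a}$, where $\|\cdot\|$ is the distance to $\Z$. Wang, Wang, You and Zhou \cite{WWYZ} removed the arithmetic condition, with error $o(n)$. Our first theorem determines the error.

\begin{theorem}\label{thm:count}
Let $\alpha$ be any irrational number and let $E\in\R$. Suppose that $\varepsilon\in(0,\eta)$ is not a corner and that $L(E,\varepsilon)>0$. Then
\[
N_n(E,\varepsilon)=2\kappa(E,\varepsilon)\,n+O(1).
\]
Moreover, for all such $\varepsilon$ outside a discrete subset, the function $g(z)=\langle\delta_0,(H(z)-E)^{-1}\delta_0\rangle$ has no zero on the line $\Im z=\varepsilon$, and for all large $n$
\[
N_n(E,\varepsilon)=2\kappa(E,\varepsilon)(n+1)-2\wind\bigl(\theta\mapsto g(\theta+i\varepsilon)\bigr).
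\]
\end{theorem}

The theorem covers critical energies, where $L(E)=0$ but $L(E,\varepsilon)>0$. The hypothesis $L(E,\varepsilon)>0$ cannot be dropped, since $D_n\equiv0$ when $f=0$, $E=0$ and $n$ is odd. In the remaining case $\kappa(E,\varepsilon)=0$, and the leading term is still correct under a mild assumption.

\begin{proposition}\label{prop:sub}
Suppose that $f$ is not constant and $\log\|k\alpha\|=o(k)$. If $E\in\R$, $\varepsilon\in(0,\eta)$ is not a corner and $L(E,\varepsilon)=0$, then $N_n(E,\varepsilon)=o(n)$.
\end{proposition}

The zero count has two applications in \cite{HS1}, and we strengthen both. We call $\alpha$ \emph{Diophantine} if for some $c>0$ and $\tau\ge1$
\begin{equation}\label{eq:DC}
\|k\alpha\|\ge c|k|^{-\tau}\qquad\text{for all }k\ne0.
\end{equation}
Let $\NN$ denote both the integrated density of states (IDS) and the associated measure.

\begin{theorem}\label{thm:IDS}
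Let $\alpha$ be Diophantine. Suppose that $E_*\in\R$, $L(E_*)>0$ and $\kappa=\kappa(E_*)\ge1$. Then $\NN$ and $L$ are H\"older continuous with exponent $1/(2\kappa)$ in a neighborhood of $E_*$.
\end{theorem}

\begin{remark}
This was conjectured by You \cite{You}. All exponents below $1/(2\kappa)$ were obtained by Han and Schlag \cites{HS1,HS2}, building on Goldstein and Schlag \cite{GS1}; see \cite{LWYZ} for a different approach at large coupling. The endpoint was known for $\kappa=1$, by Ge and Jitomirskaya \cite{GJ}. Ye and You \cite{YY} showed, for every $\kappa$ and every Diophantine $\alpha$, that no larger exponent holds in general.
\end{remark}

The second application is Anderson localization, that is, pure point spectrum with exponentially decaying eigenfunctions.

\begin{theorem}\label{thm:loc}
Let $\alpha$ be Diophantine and let $f$ be any real-analytic potential. Then for almost every $\theta\in\T$ the operator $H(\theta)$ has Anderson localization in $\{E:L(E)>0\}$. The IDS is absolutely continuous on this set.
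\end{theorem}

Bourgain and Goldstein \cite{BG} proved localization in this regime for a fixed phase and almost every frequency. Whether the frequency can be fixed instead is a well-known question; see the discussion in \cite{CSZ}. The answer was known for the almost Mathieu operator \cite{J}, for even potentials with $\kappa=1$ \cites{HS1,Han}, and for all potentials with $\kappa=1$ \cite{GJ}. It was also known for potentials that are sufficiently large in terms of $\alpha$, by Cao, Shi and Zhang \cite{CSZ}; see also \cites{El,WYZ}. To our knowledge Theorem~\ref{thm:loc} is the first non-perturbative result of this kind for general acceleration.

\begin{remark}
The exceptional set of phases in Theorem~\ref{thm:loc} is not explicit, in contrast with the even case of \cite{HS1}. We do not treat Liouville frequencies in Theorems~\ref{thm:IDS} and~\ref{thm:loc}.
\end{remark}

We now describe the proofs. Theorem~\ref{thm:count} is elementary once one has Avila's theorem that the cocycle is uniformly hyperbolic on the boundary of the strip. As in \cites{GS1,HS1,HS2}, the global count implies that a suitable determinant has at most $2\kappa$ zeros in a small disk. This bounds the resolvent at distance $\delta$ from the corners by $\delta^{-2\kappa-o(1)}$. We remove the loss by comparing the distance $\delta$ with a small power of $\delta$, which costs only a summable error. Theorem~\ref{thm:IDS} follows.

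For Theorem~\ref{thm:loc} we must exclude double resonances. Near a typical energy the zeros of $D_n$ are holomorphic functions of $E$, and the slopes of the relevant ones have limits as $n\to\infty$. A double resonance produces two exponentially close branches, which therefore have equal limiting slopes. Using a density point and the two-constants theorem, we show that branches with equal limiting slopes are translates of each other to very high precision. We then shift a branch of opposite slope by a multiple of $\alpha$ until it meets the resonant pair, and magnify. The eigenvalue curves converge to an arrangement of lines, and the translation identity survives all avoided crossings. An elementary lemma shows that no such arrangement exists.

Several ingredients come from work on Cantor spectrum. Crossing two branches of opposite slopes is an idea of Goldstein and Schlag \cite{GS2}. Han, Schlag and Yang \cite{HSY} carried it out at a fixed frequency. They discard bad energies by B\'ezout's theorem and H\"older continuity of the IDS, and they separate eigenvalues by a pigeonhole choice of scales and a lemma of Fr\"ohlich, Spencer and Wittwer \cite{FSW}. We use versions of these devices in Lemmas~\ref{lem:bezout} and~\ref{lem:sep}. The corners correspond to the dual Lyapunov exponents of \cite{GJYZ}, but we do not use duality.

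Section~\ref{sec:pre} collects preliminaries. Section~\ref{sec:count} proves Theorem~\ref{thm:count} and Proposition~\ref{prop:sub}, and Section~\ref{sec:local} gives the local zero count. Theorem~\ref{thm:IDS} is proved in Section~\ref{sec:IDS}. Section~\ref{sec:typ} studies the zeros at typical energies, and Section~\ref{sec:AL} proves Theorem~\ref{thm:loc}.

\section{Preliminaries}\label{sec:pre}

We write $\D(z,r)$ for an open disk. Distances between phases are taken modulo $1$. The constants $C,c>0$ may change from line to line.

\subsection{Determinants and Green's functions}
For an interval $\Lambda\subset\Z$ let $H_\Lambda$ be the restriction of $H$ to $\Lambda$. Put $D_\Lambda=\det(E-H_\Lambda)$, $G_\Lambda=(H_\Lambda-E)^{-1}$ and $G=G_\Z$. Translating $\Lambda$ by $m$ amounts to replacing $z$ by $z+m\alpha$. The $n$-step transfer matrix is
\begin{equation}\label{eq:M}
M_n(z,E)=\begin{pmatrix}D_n(z)&-D_{n-1}(z+\alpha)\\ D_{n-1}(z)&-D_{n-2}(z+\alpha)\end{pmatrix}\in \mathrm{SL}(2,\C).
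\end{equation}
By Cramer's rule, $|G_{[a,b]}(j,k)|=|D_{[a,j-1]}D_{[k+1,b]}/D_{[a,b]}|$ for $j\le k$. If $H\psi=E\psi$ on $[a,b]$, then
\begin{equation}\label{eq:exp}
\psi_m=-G_{[a,b]}(m,a)\psi_{a-1}-G_{[a,b]}(m,b)\psi_{b+1},\qquad m\in[a,b].
\end{equation}

\subsection{Lyapunov exponent and acceleration}
For $E\in\C$ put $L(E,y)=\lim_n\frac1n\int_\T\log\|M_n(\theta+iy,E)\|\,d\theta$. Note that $L(\overline E,-y)=L(E,y)$. Call the height $y$ \emph{hyperbolic} if the cocycle on the line $\Im z=y$ is uniformly hyperbolic.

\begin{theorem}[{\cite[Theorems 5 and 6]{Av}}]\label{thm:avila}
The function $L(E,\cdot)$ is convex and piecewise affine, with slopes in $2\pi\Z$. If $L(E,y)>0$, then $y$ is hyperbolic if and only if it is not a corner.
\end{theorem}

We also use the following standard facts; see \cites{Av,DF,GJYZ}. A height is hyperbolic if and only if $H(z)-E$ is invertible for all $z$ on the line. If it is not hyperbolic, then $H(z)\psi=E\psi$ has a nonzero bounded solution for some $z$ on the line. Hyperbolicity is an open condition on $(E,y)$. Where it holds, the stable and unstable directions are holomorphic in $(z,E)$, $L$ is harmonic in $E$, and $\kappa$ is locally constant.

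\subsection{Large deviation estimates}
The next lemma goes back to \cite[Proposition 2.11]{GS1}. In this form it is \cite[Theorem 3.1(2)]{WWYZ}, with $K=n^{1/(\tau+2)}$ in the notation of that paper.

\begin{lemma}\label{lem:LDT}
Let $\alpha$ be Diophantine, and let $(E,y)$ range over a compact subset of $\C\times(-\eta,\eta)$ on which $L$ has a positive lower bound. There is $\sigma\in(0,1)$ such that for large $n$, uniformly in $(E,y)$,
\[
\bigl|\{\theta\in\T:\ \tfrac1n\log|D_n(\theta+iy,E)|<L(E,y)-n^{-\sigma}\}\bigr|<\tfrac12e^{-n^\sigma}.
\]
\end{lemma}

\subsection{Two facts about analytic functions}
The first is Ostrowski's theorem \cite[Appendix A]{Os}. The second is a standard consequence of Cartan's estimate \cite[Lecture 11]{Le}.
\begin{itemize}
\item[(F1)] If two monic polynomials of degree $p$ have bounded roots and their coefficients differ by at most $\delta$, then their roots can be matched to within $Cp^2\delta^{1/p}$.
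\item[(F2)] Let $h$ be holomorphic with $|h|\le1$ on $\D(0,2)$. If $|h|\le\delta$ on a subset of $[-1,1]$ of measure $m$, then $|h|\le\delta^{c/\log(4/m)}$ on $\D(0,3/2)$.
\end{itemize}

\section{The acceleration via an exact zero count}\label{sec:count}

In this section $\alpha$ is any irrational number. Put $g(z)=G(z,E)(0,0)$. Call a hyperbolic height \emph{admissible} if $g$ has no zero on the corresponding line, and then put $w(y)=\wind(\theta\mapsto g(\theta+iy))$.

\begin{theorem}\label{thm:exact}
Let $E\in\C$. The non-admissible heights form a discrete subset of the hyperbolic ones. Let $y_1<y_2$ be admissible. Then for large $n$, locally uniformly in $E$, we have $|D_n|\ge2$ on both lines, and the number of zeros of $D_n$ in $y_1<\Im z<y_2$ is
\[
(n+1)\bigl(\kappa(E,y_2)-\kappa(E,y_1)\bigr)+w(y_1)-w(y_2).
\]
\end{theorem}

\begin{proof}
Near a hyperbolic line let $\psi^\pm$ be the solutions that decay at $\pm\infty$, and let $\mathcal W=\psi_0^+\psi_1^--\psi_0^-\psi_1^+$. Then $g=-\psi_0^+\psi_0^-/\mathcal W$. If $g$ vanished identically in a strip, then so would $\psi^+_0$ or $\psi_0^-$. Shifting $z$ by $\alpha$, we would get $\psi^+\equiv0$ or $\psi^-\equiv0$, which is absurd. This proves the first claim.

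Near an admissible line the functions $\mu_\pm=\psi_1^\pm/\psi_0^\pm$ are holomorphic and zero-free. The solution with $u_0=0$ and $u_1=1$ is $u=(\psi_0^+\psi^--\psi_0^-\psi^+)/\mathcal W$, and $u_{n+1}=D_n(z+\alpha)$. Hence
\[
D_n(z+\alpha)=-g(z)\Bigl(\prod_{j=0}^n\mu_-(z+j\alpha)-\prod_{j=0}^n\mu_+(z+j\alpha)\Bigr).
\]
We have $\int_\T\log|\mu_\mp(\theta+iy)|\,d\theta=\pm L(E,y)$. By unique ergodicity, the first product grows exponentially and the second decays exponentially, uniformly on the line and locally uniformly in $E$. So for large $n$ the winding number of $D_n$ is $w(y)+(n+1)\wind\mu_-$. Differentiating the integral in $y$ gives $\wind\mu_-=-\kappa(E,y)$. The argument principle finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The heights $\pm\varepsilon$ are hyperbolic by Theorem~\ref{thm:avila}. For real $E$ we have $g(\bar z)=\overline{g(z)}$, so $w(-\varepsilon)=-w(\varepsilon)$. Also $\kappa(E,-\varepsilon)=-\kappa(E,\varepsilon)$. This gives the exact formula for admissible $\varepsilon$. Any other $\varepsilon$ lies between two admissible heights with the same acceleration, and $N_n$ is monotone in $\varepsilon$.
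\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sub}]
Here $L(E,\cdot)$ vanishes near $[-\varepsilon,\varepsilon]$, so $\|M_n\|\le e^{o(n)}$ on a slightly wider strip. By Jensen's formula it suffices to show that $\sup_\T|D_n|\ge e^{-o(n)}$. Suppose instead that $D_n\approx0$ along a subsequence, where $\approx$ means equality on $\T$ up to an exponentially small error.

Put $d=D_{n-1}$. Since $\det M_n=1$, we have $d(\theta)d(\theta+\alpha)\approx1$, and so $d(\theta+2\alpha)\approx d(\theta)$. The Fourier coefficients of $d$ are bounded by $e^{o(n)-c|k|}$. The assumption on $\alpha$ therefore gives $d\approx\pm1$. By \eqref{eq:M} and the three-term recursion, $M_{n+1}\approx\mp I$. The identity $M_1(\theta+(n+1)\alpha)M_{n+1}(\theta)=M_{n+1}(\theta+\alpha)M_1(\theta)$ now yields $f(\cdot+(n+1)\alpha)\approx f$. If $k\ne0$ and $\hat f(k)\neq0$, then $\|k(n+1)\alpha\|$ is exponentially small. This is a contradiction.
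\end{proof}

\section{The local zero count}\label{sec:local}

From now on $\alpha$ is Diophantine. We fix $E_*\in\R$ with $L_*=L(E_*)>0$ and $\kappa=\kappa(E_*)\ge1$. Choose $\varepsilon>0$ so that $L(E_*,y)=L_*+2\pi\kappa|y|$ for $|y|\le4\varepsilon$, $\kappa\varepsilon\le10^{-4}L_*$, and $3\varepsilon$ is admissible. Then the following hold for all $E$ in a small complex disk $\U$ centered at $E_*$.
\begin{itemize}
\item[(S1)] The heights $\varepsilon/2\le|y|\le3\varepsilon$ are hyperbolic, with acceleration $\pm\kappa$. List the corners in between as $\gamma_1(E)\le\dots\le\gamma_{2\kappa}(E)$, repeated according to the jump of the acceleration. Then
\begin{equation}\label{eq:L}
L(E,y)=h_*(E)+\pi\sum_j|y-\gamma_j(E)|,\qquad |y|\le3\varepsilon,
\end{equation}
where $h_*(E)=\frac12(L(E,\varepsilon)+L(E,-\varepsilon))-2\pi\kappa\varepsilon$ is harmonic near $\overline\U$.
\item[(S2)] For $|y|,|\Im z|\le3\varepsilon$ we have $L(E,y)\ge0.995L_*$ and $\|M_n(z,E)\|\le Ce^{1.005L_*n}$.
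\item[(S3)] For large $n$ we have $|D_n|\ge2$ on $|\Im z|=3\varepsilon$, and $D_n$ has at most $2\kappa n+C$ zeros in between.
\end{itemize}
The lower bound in (S2) follows from \eqref{eq:L}. The upper bound holds on $|\Im z|=3\varepsilon$ by unique ergodicity, and inside by the maximum principle. Property (S3) follows from Theorem~\ref{thm:exact}.

For $|\Lambda|=n$, define $\tilde H_\Lambda$ and $\tilde D_\Lambda$ by replacing $f$ with its Fourier partial sum of order $n^2$. On $|\Im z|\le3\varepsilon$ we have $\|\tilde H_\Lambda-H_\Lambda\|\le e^{-cn^2}$ and $|\tilde D_\Lambda-D_\Lambda|\le1$. Let $Z_n(E)$ be the zero set of $\tilde D_n(\cdot,E)$ in this strip. By Rouch\'e's theorem it has at most $Cn$ points, and none on the boundary. With $\sigma$ as in Lemma~\ref{lem:LDT}, put
\[
\rho_\ell=e^{-\ell^\sigma},\qquad W_\ell=\lfloor\rho_\ell^{-1/(100\tau)}\rfloor,\qquad c_0=L_*/5 .
\]
The scale $\ell$ is always large. A site $m\in\Z$ is \emph{good} for $(z,E)$ at scale $\ell$ if $\dist(z+m\alpha,Z_\ell(E))>\rho_\ell$.

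\begin{lemma}\label{lem:good}
Let $E\in\U$ and $|\Im z|\le2\varepsilon$.
\begin{itemize}
\item[(a)] If $m$ is good and $I=[m,m+\ell-1]$, then $|G_I(a,b)|\le e^{0.06L_*\ell-L_*|a-b|}$.
\item[(b)] Let $J$ be $\Z$ or a finite interval with $|J|\ge\ell$. If all sites of $J$ are good, then $|G_J(a,b)|\le e^{L_*\ell-c_0|a-b|}$.
\item[(c)] Suppose that the first $T$ and the last $T$ sites of a finite interval $\Lambda$ are good, where $\ell^2\le T\le|\Lambda|$. Then every unit vector $u$ supported in $\Lambda$ satisfies
\[
\|(H(z)-E)u\|\le e^{-cT}+e^{2L_*\ell}\|(H_\Lambda(z)-E)u\|.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may take $m=0$. The function $1.01L_*\ell-\log|\tilde D_\ell|$ is positive and harmonic on $\D(z,\rho_\ell)$. By Lemma~\ref{lem:LDT} it is at most $0.02L_*\ell$ at some point within $\rho_\ell/2$ of $z$. Harnack's inequality gives $\log|\tilde D_\ell(z)|\ge0.95L_*\ell$. Now use Cramer's rule and (S2).

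(b) Let $J$ be finite. Each $a\in J$ lies in an interval $I\subset J$ of length $\ell$, at distance at least $\ell/3$ from those endpoints of $I$ that are not endpoints of $J$. By (a) and \eqref{eq:exp}, $H_J-E$ has trivial kernel. By the resolvent identity, $X=\max_a e^{c_0|a-b|}|G_J(a,b)|$ satisfies $X\le e^{0.06L_*\ell}+2e^{-L_*\ell/4+c_0\ell}X$. This gives the bound. For $J=\Z$, pass to the limit.

(c) Apply (b) to the first $T$ and to the last $T$ sites, to bound $u$ at the two endpoints of $\Lambda$.
\end{proof}

Fix a scale $\ell$, a radius $r\in[\rho_\ell^{1/2},\rho_\ell^{1/10}]$, and a \emph{center} $(z_0,E)$ with $|\Im z_0|\le\varepsilon$ and $E\in\U$. Write $W=W_\ell$. We make the following definitions relative to these data.

A site $m$ is \emph{free} if $\dist(z_0+m\alpha,Z_\ell(E))>3r$. A free site is good for all $z\in\D(z_0,2r)$. By \eqref{eq:DC} we have $\|k\alpha\|\gg r$ for $0<|k|\le2W^2$. Hence at most $C\ell$ sites of $[-W^2,W^2]$ are not free.

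For $T\ge\ell^2$, an integer is a \emph{$T$-cut} if all sites within distance $T$ of it are free. Every subinterval of $[-W,W]$ of length $C\ell T$ contains a $T$-cut. An interval $\Lambda=(a,b]\subset[-W,W]$ of length at least $T$ is \emph{$T$-padded} if $a$ and $b$ are $T$-cuts. We omit $T$ when $T=\ell^2$. Lemma~\ref{lem:good}(c) applies to such an interval for all $z\in\D(z_0,2r)$.

Since $\ell W^2\rho_\ell\ll r$, there is a disk $\mathcal D=\D(z_0,r')$ with $r<r'<2r$ such that all sites of $[-W^2,W^2]$ are good for all $z\in\partial\mathcal D$. Let $\nu(J)$ be the number of zeros of $D_J(\cdot,E)$ in $\mathcal D$, and let $P_J$ be the monic polynomial with these zeros.

\begin{proposition}\label{prop:local}
\begin{itemize}
\item[(a)] Let $J_1=(a,b]$ and $J_2=(b,b']$ be subintervals of $[-W^2,W^2]$ of length at least $\ell^2$. If $b$ is a cut, then $\nu(J_1\cup J_2)=\nu(J_1)+\nu(J_2)$.
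\item[(b)] If $\Lambda$ is padded, then $\nu(\Lambda)\le2\kappa$, and for $z\in\mathcal D$
\begin{equation}\label{eq:PG}
|P_\Lambda(z)G_\Lambda(z,E)(j,k)|\le e^{L_*\ell-c_0|j-k|}.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
(a) Put $J=J_1\cup J_2$ and
\[
\chi_J=\frac{D_J}{D_{J_1}D_{J_2}}=1-G_{J_1}(b,b)\,G_{J_2}(b+1,b+1).
\]
Define $\chi_I$ in the same way for $I=(b-\ell^2/2,b+\ell^2/2]$, split at $b$ into $I_1$ and $I_2$. All sites of $I$ are free, so $\chi_I$ has no zeros or poles in $\mathcal D$. On $\partial\mathcal D$, Lemma~\ref{lem:good}(b) and the resolvent identity give $|\chi_J-\chi_I|\le e^{-c\ell^2}$. Moreover $1/\chi_I=1+G_I(b,b)G_{I_2}(b+1,b+1)$ is $O(e^{2L_*\ell})$ there. So $\chi_J$ has winding number zero on $\partial\mathcal D$.

(b) Let $N=W^2$ and $2W\le m\le N-2W$. By (a), $\nu([-m,N-1-m])\ge\nu(\Lambda)$. This means that $D_N$ has at least $\nu(\Lambda)$ zeros in $\mathcal D-m\alpha$. These disks are disjoint, so (S3) gives $\nu(\Lambda)(N-4W)\le2\kappa N+C$. Hence $\nu(\Lambda)\le2\kappa$.

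Finally, $P_\Lambda G_\Lambda$ is holomorphic in $\mathcal D$, and \eqref{eq:PG} holds on $\partial\mathcal D$ by Lemma~\ref{lem:good}(b). The maximum principle finishes the proof.
\end{proof}

By \eqref{eq:exp} and \eqref{eq:PG}, if $\Lambda=(a,b]$ is padded, $z\in\mathcal D$ and $H(z)\psi=E\psi$, then for $m\in\Lambda$
\begin{equation}\label{eq:Ppsi}
|P_\Lambda(z)\psi_m|\le Ce^{L_*\ell-c_0\min(m-a,\,b-m)}\max(|\psi_a|,|\psi_{b+1}|).
\end{equation}

\section{H\"older regularity of the IDS}\label{sec:IDS}

Put $d(z)=\min_j|\Im z-\gamma_j(E)|$. In this section $\|G\|=\sup_a\sum_b|G(a,b)|$. Since $G$ is symmetric, this dominates the norm on $\ell^2$.

\begin{theorem}\label{thm:res}
For $E\in\U$ and $|\Im z|\le\varepsilon$ we have $\|G(z,E)\|\le C\,d(z)^{-2\kappa}$.
\end{theorem}

\begin{proof}
Let $\delta$ be small and put $\lambda=\log(1/\delta)$. All estimates are uniform in $E\in\U$.

\emph{Step 1: a crude bound.} We claim that
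\begin{equation}\label{eq:crude}
\|G(z)\|\le\exp(\lambda^{3/\sigma})\qquad\text{if }d(z)\ge\delta.
\end{equation}
Take $\ell=\lceil\lambda^{2/\sigma}\rceil$, so that $\ell\rho_\ell\ll\delta$. There are two horizontal lines within $\delta/2$ of $z$, one on each side, at distance more than $\rho_\ell$ from $Z_\ell(E)$. On these lines Lemma~\ref{lem:good}(b) applies with $J=\Z$. Between them $G$ is holomorphic by Theorem~\ref{thm:avila}. The maximum principle gives \eqref{eq:crude}. In particular,
\[
A(\delta)=1+\sup\{d(z)^{2\kappa}\|G(z)\|:\ E\in\U,\ |\Im z|\le\varepsilon,\ d(z)\ge\delta\}
\]
is finite. We must show that it stays bounded as $\delta\to0$.

\emph{Step 2: a local model.} Let $d(z_0)=\delta$. Now take $\ell=\lceil\lambda^{1/2}\rceil$, $r=\rho_\ell^{1/2}$ and $T=\lceil\lambda^{4/\sigma}\rceil$. Since $\ell T\ll W_\ell$, there is a $T$-padded interval $\Lambda\supset[-T,T]$ for the center $(z_0,E)$. Put $P=P_\Lambda$ and $F(z)=P(z)G_\Lambda(z)(0,\cdot)\in\ell^1$. Both $e^\ell$ and $1/r$ are $\delta^{-o(1)}$. So \eqref{eq:PG} and Cauchy's estimate give
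\begin{equation}\label{eq:F}
\|F\|_1+\|F'\|_1\le\delta^{-o(1)}\qquad\text{on }\D(z_0,r/2).
\end{equation}
By Lemma~\ref{lem:good}(c) and \eqref{eq:crude}, every zero $\xi$ of $P$ satisfies $d(\xi)<\delta^2$. Hence, if $z\in\mathcal D$ and $d(z)\ge\delta$, each linear factor of $P(z)$ has modulus at least $\delta-\delta^2$. For such $z$, the resolvent identity, \eqref{eq:PG} and \eqref{eq:crude} give
\begin{equation}\label{eq:comp}
\|G(z)(0,\cdot)-G_\Lambda(z)(0,\cdot)\|_1\le C\delta^{-2\kappa}e^{L_*\ell-c_0T}\exp(\lambda^{3/\sigma})\le1.
\end{equation}

\emph{Step 3: comparison of two distances.} Put $\beta=1/(32\kappa)$. We claim that
\begin{equation}\label{eq:rec}
1+\delta^{2\kappa}\|G(z_0)(0,\cdot)\|_1\le(1+C\delta^\beta)A(\delta^{1/2}).
\end{equation}
If $P$ has fewer than $2\kappa$ zeros in $\D(z_0,\delta^{1/2})$, then $|P(z_0)|\ge c\delta^{2\kappa-1/2}$. In that case \eqref{eq:rec} follows from \eqref{eq:F} and \eqref{eq:comp}.

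Otherwise $P$ has degree $2\kappa$, and all its zeros lie in that disk. Consider the numbers $\delta'=\delta^{1/8+2k\beta}$ for $0\le k\le2\kappa$. They lie in $[\delta^{1/4},\delta^{1/8}]$, and the $2\kappa+1$ intervals $[\delta^\beta\delta',2\delta']$ are disjoint. Choose $\delta'$ so that its interval contains none of the numbers $|\Im z_0-\gamma_j|$. Then $z'=z_0+i\delta'$ satisfies
\[
d(z')\ge(1-\delta^\beta)\delta'\ge\delta^{1/2},\qquad |P(z')|\le\bigl((1+\delta^\beta)\delta'\bigr)^{2\kappa}.
\]
By \eqref{eq:comp}, $\|F(z')\|_1\le(1+C\delta^\beta)(A(\delta^{1/2})-1)+\delta^\beta$. By \eqref{eq:F}, $\|F(z_0)-F(z')\|_1\le\delta^\beta$. Since $|P(z_0)|\ge(\delta-\delta^2)^{2\kappa}$, another use of \eqref{eq:comp} proves \eqref{eq:rec}.

The other rows of $G(z_0)$ correspond to the phases $z_0+m\alpha$. So \eqref{eq:rec} implies $A(\delta^2)\le(1+C\delta^\beta)A(\delta)$ for all small $\delta$. The resulting infinite product converges.
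\end{proof}

\begin{corollary}\label{cor:corner}
Let $E,E'\in\U$.
\begin{itemize}
\item[(a)] If $|\Im z|\le\varepsilon$ and $\|(H(z)-E)u\|\le\delta$ for a unit vector $u$, then $d(z)\le C\delta^{1/(2\kappa)}$.
\item[(b)] $|\gamma_j(E)-\gamma_j(E')|\le C|E-E'|^{1/(2\kappa)}$ for every $j$.
\end{itemize}
\end{corollary}

\begin{proof}
Part (a) is immediate. For (b), take a height at distance more than $C|E-E'|^{1/(2\kappa)}$ from all $\gamma_j(E)$. By a Neumann series it stays hyperbolic along the segment from $E$ to $E'$, so its acceleration does not change. Hence each component of the set of remaining heights contains equally many corners for $E$ and for $E'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:IDS}]
By \eqref{eq:L} and Corollary~\ref{cor:corner}(b), $L(E)$ is $1/(2\kappa)$-H\"older on the complex disk $\U$. For real $x$, the Thouless formula gives
\begin{equation}\label{eq:thouless}
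L(x+ih)-L(x)=\frac12\int\log\Bigl(1+\frac{h^2}{(x-x')^2}\Bigr)d\NN(x')\ge\frac{\log2}2\,\NN([x-h,x+h]).
\end{equation}
The theorem follows.
\end{proof}

\section{Zeros at typical energies}\label{sec:typ}

\subsection{Holomorphic branches}

\begin{lemma}\label{lem:bezout}
For large $n$ there is a set $\mathcal E_n$ of at most $n^{10}$ points with the following property. On every disk in $\U\setminus\mathcal E_n$, the points of $Z_n(E)$ are given by holomorphic functions $\phi(E)$ that never meet. For any two of them, $\phi'-\tilde\phi'$ is either identically zero or zero-free.
\end{lemma}

\begin{proof}
Regard $\tilde D_n$ as a Laurent polynomial in $w=e^{2\pi iz}$ and a polynomial in $E$. Let $Q(w,E)$ be the product of its distinct irreducible factors that depend on $w$, other than $w$ itself. Then $\deg Q\le3n^3$. Put into $\mathcal E_n$ the zeros of the resultant of $Q$ and $\partial_wQ$. Away from these the roots are holomorphic and distinct, and they never lie on $|\Im z|=3\varepsilon$.

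Along a root, $\phi'=-\partial_EQ/(2\pi iw\,\partial_wQ)$. So $\phi'=\tilde\phi'$ is a polynomial equation of degree at most $6n^3$ on the curve $\{Q(w,E)=Q(\tilde w,E)=0\}$, which has degree at most $9n^6$. By B\'ezout's theorem, it has at most $54n^9$ solutions on those components where it does not hold identically. Add their $E$-coordinates to $\mathcal E_n$.
\end{proof}

Put
\[
d_n=n^{-24\kappa},\qquad R_n=d_n^{4\kappa},\qquad \epsilon_n=\rho_n^{1/4}.
\]
Call $x\in\U\cap\R$ \emph{generic} if $\kappa(x)=\kappa$ and $\D(x,2d_n)\subset\U\setminus\mathcal E_n$ for all $n\ge n_1(x)$. The condition $\kappa(x)=\kappa$ means that all $\gamma_j(x)$ vanish. We have $n^{10}d_n^{1/(2\kappa)}=n^{-2}$. So by the H\"older estimate for $\NN$ and the Borel--Cantelli lemma, $\NN$-almost every $x\in\U$ with $\kappa(x)=\kappa$ is generic.

Let $x$ be generic and $n\geq n_1(x)$. We call the functions $\phi$ on $\D(x,2d_n)$ the \emph{branches} at scale $n$. There are at most $Cn$ of them, and they have the following properties.
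\begin{itemize}
\item[(B1)] $|\phi'|\le C/d_n$ and $|\phi''|\le C/d_n^2$ on $\D(x,d_n)$.
\item[(B2)] Either $\phi$ is \emph{real}, meaning that it is real on the real axis, and then $|\phi'|\ge c$ there; or else $|\Im\phi|\ge cd_n$ on $\D(x,d_n)$.
\item[(B3)] If $\phi,\tilde\phi$ are real and $\mu=\phi'(x)-\tilde\phi'(x)$, then $|\phi'-\tilde\phi'-\mu|\le n^{-3}|\mu|+2e^{-n}$ on $\D(x,R_n)$. The same bound holds with $\Im(\phi-\tilde\phi)(E)/\Im E$ in place of $\phi'-\tilde\phi'$.
\end{itemize}

Property (B1) holds because $\Im\phi$ is bounded.

For (B2), note that $|\Im E|\le C|\Im\phi(E)|$, because $\tilde H$ is self-adjoint at the phase $\Re\phi(E)$. The function $\overline{\phi(\bar E)}$ is also a branch. So if $\phi$ is real at one real point, it is real at all of them. Otherwise $\Im\phi$ never vanishes, and Harnack's inequality applies.

For (B3), suppose that $h=\phi'-\tilde\phi'$ is zero-free. Apply Harnack's inequality to the positive harmonic function $\log(C/|d_nh|)$ on $\D(x,d_n)$. If $|\mu|\ge e^{-2n}$, it gives $|h'/h|\le Cn/d_n$ on $\D(x,R_n)$. If $|\mu|<e^{-2n}$, it gives $|h|\le e^{-n}$ there. The last assertion of (B3) follows by integrating vertically.

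\subsection{Limiting slopes}
Put $\Omega_n(x)=\{E\in\D(x,R_n):\Im E\ge\rho_n^{1/2}\}$. We say that a real branch at scale $n$ has \emph{type $t$} if $|\phi'(x)-t|\le\epsilon_n$.

\begin{lemma}\label{lem:slope}
For generic $x$ the limits $t_j=t_j(x)=\lim_{h\downarrow0}\gamma_j(x+ih)/h$ exist, and
\[
t_1\le\dots\le t_\kappa<0<t_{\kappa+1}\le\dots\le t_{2\kappa}.
\]
If $n$ is large in terms of $n_1(x)$ and $E\in\Omega_n(x)$, then the following hold at scale $n$.
\begin{itemize}
\item[(a)] $|\gamma_j(E)-t_j\Im E|\le n^{-1}\Im E$.
\item[(b)] Every branch with $|\Im\phi(E)-\gamma_j(E)|\le2\rho_n$ is real and has type $t_j$.
\item[(c)] If $\phi,\tilde\phi$ have type $t_j$, then $|\Im\phi(E)-\gamma_j(E)|\le C\epsilon_n\Im E$, and $|\phi'-\tilde\phi'|\le C\epsilon_n$ on $\D(x,R_n)$.
\item[(d)] If $t_i=t_j$, then $|\gamma_i(E)-\gamma_j(E)|\le C\epsilon_n$.
\end{itemize}
\end{lemma}

\begin{proof}
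A corner is not hyperbolic. So by Lemma~\ref{lem:good}(b), $\gamma_j(E)$ lies within $\rho_n$ of $\Im\phi(E)$ for some branch $\phi$. On $\D(x,R_n)$ we have $|\gamma_j|\le Cd_n^2$ by Corollary~\ref{cor:corner}(b). By (B2), every branch whose imaginary part is within $2\rho_n$ of a corner is real.

Let $E_n=x+i\rho_n^{1/2}$, and choose a branch $\phi_n$ with $|\Im\phi_n(E_n)-\gamma_j(E_n)|\le\rho_n$. Consider the continuous function $u(E)=(\gamma_j(E)-\Im\phi_n(E))/\Im E$ on $\Omega_n(x)$. By (B3), each of its values lies within $n^{-3}|\mu|+2\rho_n^{1/2}$ of one of the numbers $\mu=\phi'(x)-\phi_n'(x)$. There are at most $Cn$ such numbers. With $b=n^2\rho_n^{1/2}$, the corresponding intervals cover a part of $[-b,b]$ of measure at most $Cb/n$. So $u$ omits a value in $[b/2,b]$ and a value in $[-b,-b/2]$. Since $|u(E_n)|\le\rho_n^{1/2}$ and $\Omega_n(x)$ is connected,
\begin{equation}\label{eq:u}
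|\gamma_j(E)-\Im\phi_n(E)|\le n^2\rho_n^{1/2}\Im E\qquad\text{on }\Omega_n(x).
\end{equation}
By (B1),
\[
\gamma_j(E)/\Im E=\phi_n'(x)+O\bigl(n^2\rho_n^{1/2}+|E-x|d_n^{-2}\bigr).
\]
Use this at $E=E_n$ for the scales $n$ and $n+1$. It gives $|\phi_n'(x)-\phi_{n+1}'(x)|\le\rho_n^{1/3}$. Hence $\phi_n'(x)$ converges to a number $t_j$, and $|\phi_n'(x)-t_j|\le\epsilon_n/2$. This proves (a) and the existence of the limits. Parts (b) and (c) follow from \eqref{eq:u} and (B3). Part (d) follows from (c).

By (B2), $t_j\ne0$. For $\Im E>0$ the height $0$ is hyperbolic, so $\kappa(E,0)$ is constant in the upper half-plane. It vanishes for large $|E|$. Therefore exactly $\kappa$ corners lie on each side of $0$.
\end{proof}

\begin{corollary}\label{cor:ac}
The restriction of $\NN$ to the generic energies is absolutely continuous.
\end{corollary}

\begin{proof}
By \eqref{eq:L}, \eqref{eq:thouless} and Lemma~\ref{lem:slope}, $\NN([x-h,x+h])=O(h)$ at every generic $x$. The singular part of $\NN$ is carried by the points where the symmetric derivative is infinite.
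\end{proof}

\subsection{Rigidity of equal slopes}
At almost every energy, part (d) of Lemma~\ref{lem:slope} can be improved by a whole exponential. Call a generic energy $x$ \emph{rigid} if there is $c>0$ such that for all large $s$, whenever $t_i(x)=t_j(x)$,
\begin{equation}\label{eq:rigid}
|\gamma_i(E)-\gamma_j(E)|\le\exp(-W_s^{c})\qquad\text{for }|E-x|\le R_s/4,\ \ \Im E\ge W_s^{-c}.
\end{equation}

\begin{proposition}\label{prop:rigid}
Lebesgue-almost every generic energy is rigid. Hence so is $\NN$-almost every generic energy.
\end{proposition}

\begin{proof}
The generic energies form a countable union of measurable sets $X$, on each of which $n_1$ is bounded and the pattern of equalities among the $t_j$ is constant. Let $x\in X$ be a density point of $X$, and let $t$ be one of the $t_j(x)$. We work at a large scale $\ell=s$, and put
\[
\rho=\rho_s,\quad W=W_s,\quad r=\rho^{1/8},\quad \delta_1=e^{-W^{1/2}},\quad \Omega=\{E\in\D(x,R_s):\Im E>1/W\}.
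\]

\emph{Step 1: zeros near a branch.} Let $\phi$ be a branch of type $t$. Suppose that $m$ is not free for the center $(\phi(E),E)$, for some $E\in\Omega$. Then $\phi(E)+m\alpha$ is within $3r$ of $\tilde\phi(E)$ for some branch $\tilde\phi$, which is real by (B2). Compare imaginary parts and use (B3). This gives $|\phi'-\tilde\phi'|\le CrW$ on $\D(x,R_s)$, and therefore
\[
\|\phi(x)+m\alpha-\tilde\phi(x)\|\le CrW\le\rho^{1/10}.
\]
For each $\tilde\phi$ this allows at most one $m\in[-W^2,W^2]$. So there is a single interval $\Lambda_\phi\supset[-W/2,W/2]$ that is $W^{2/3}$-padded for all these centers.

Let $E\in\Omega$, and let $\xi\in\D(\phi(E),r)$ be a zero of $D_{\Lambda_\phi}(\cdot,E)$. By Lemma~\ref{lem:good}(c) and Corollary~\ref{cor:corner}(a), $|\Im\xi-\gamma_j(E)|\le\delta_1$ for some $j$. Since $r\ll1/W$, Lemma~\ref{lem:slope}(a),(c) force $t_j=t$. By Lemma~\ref{lem:good}(b), some $m\in\Lambda_\phi$ is not good for $(\xi,E)$. So $\xi+m\alpha$ is within $\rho$ of some $\tilde\phi(E)$, and $\tilde\phi$ has type $t$ by Lemma~\ref{lem:slope}(b).

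By Lemma~\ref{lem:slope}(c), $\xi-\phi(E)$ is therefore within $C\epsilon_s$ of one of at most $CsW$ points that do not depend on $E$. Since $sW\epsilon_s\ll r$, there is $r_\phi\in(r/2,r)$ such that no zero lies on the circle $|\xi-\phi(E)|=r_\phi$, for any $E\in\Omega$.

Let $\xi_1(E),\dots,\xi_p(E)$ be the zeros inside these circles, for all branches $\phi$ of type $t$, lifted to $\C$ so that they are bounded. By Proposition~\ref{prop:local}, $p\le Cs$. Their symmetric functions are holomorphic on $\Omega$. We have shown:
\begin{itemize}
\item[(i)] each $\Im\xi_k(E)$ is within $\delta_1$ of some $\gamma_j(E)$ with $t_j=t$.
\end{itemize}
The converse also holds:
\begin{itemize}
\item[(ii)] each $\gamma_j(E)$ with $t_j=t$ is within $\delta_1$ of some $\Im\xi_k(E)$.
\end{itemize}
Indeed, there is a nonzero bounded solution $\psi$ at some phase $z$ with $\Im z=\gamma_j(E)$. After a shift, $|\psi_{\lfloor s/2\rfloor}|\ge\frac12\|\psi\|_\infty$. By Lemma~\ref{lem:good}(a) and \eqref{eq:exp}, the site $0$ is not good. So $z$ is within $\rho$ of $\phi(E)$ for some branch $\phi$, which has type $t$. Now \eqref{eq:Ppsi} gives $|P_{\Lambda_\phi}(z)|\le e^{-cW}$, so there is a zero within $\delta_1$ of $z$.

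\emph{Step 2: propagation of smallness.} Let $\xi_*$ be the mean of the $\xi_k$. Let $e(E)$ be any coefficient of the polynomial
\[
\Pi_E(Y)=\prod_k\bigl(Y-\xi_k(E)+\xi_*(E)\bigr).
\]
It is holomorphic on $\Omega$ and bounded by $e^{Cs}$. Note that $s$ is bounded by a power of $\log W$.

Let $n$ be the largest integer with $R_n\ge5/W$, so that $n\ge W^c$. Let $x'\in X$ with $|x'-x|\le R_s/4$. The disk $\D(x'+3i/W,1/W)$ lies in $\Omega\cap\Omega_n(x')$. We have $t_i(x')=t_j(x')$ whenever $t_i(x)=t_j(x)$. So by (i) and Lemma~\ref{lem:slope}(d), applied at $x'$, the roots of $\Pi_E$ have imaginary parts $O(\epsilon_n+\delta_1)$ on this disk. Hence $|\Im e|\le e^{Cs}(\epsilon_n+\delta_1)$ there, and
\begin{equation}\label{eq:small}
|e'(x'+3i/W)|\le\exp(-W^{c_1})
\end{equation}
for some $c_1\in(0,1)$ independent of $s$ and $x'$.

Consider the upper half-disk with center $x+3i/W$ and radius $R_s/2$. On it $|e'|\le e^{Cs}W$. Since $x$ is a density point, the points in \eqref{eq:small} fill at least half of the middle half of its base. Their harmonic measure is therefore at least $cW^{-c_1/2}$ at every point of
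\[
\Omega'=\{E:\ |E-x|\le R_s/4,\ \Im E\ge W^{-c_1/2}\}.
\]
The two-constants theorem gives $|e'|\le\exp(-W^{c_1/3})$ on the convex set $\Omega'$.

Finally, apply Lemma~\ref{lem:slope}(d) at $x$, with the largest $n$ such that $R_n>W^{-c_1/2}$. It shows that at $E=x+iW^{-c_1/2}$ the roots of $\Pi_E$ have imaginary parts at most $\exp(-W^{c})$. By (F1), the same holds on all of $\Omega'$, with a smaller $c$. Together with (ii) this gives \eqref{eq:rigid}. The last assertion follows from Corollary~\ref{cor:ac}.
\end{proof}

\section{Anderson localization}\label{sec:AL}

The following theorem excludes double resonances at rigid energies, for all phases at once.

\begin{theorem}\label{thm:nodouble}
Let $x$ be rigid and let $0<\beta<1$. Then for all large $n$ and all $\theta\in\T$ there are no two unit vectors $u_1,u_2$, with disjoint supports in $[-n,n]$, such that
\[
\|(H(\theta)-x)u_i\|\le e^{-n^\beta},\qquad i=1,2.
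\]
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:loc}, assuming Theorem~\ref{thm:nodouble}}
Let $x$ be rigid, let $\theta\in\T$, and let $\psi\neq0$ be a polynomially bounded solution of $H(\theta)\psi=x\psi$. We show that $\psi$ decays exponentially.

For large $|k|$ take $\ell=\lceil|k|^{1/10}\rceil$, $r=\rho_\ell^{1/2}$ and the center $(\theta,x)$. For $m=0$ and $m=k$, choose a padded interval $\Lambda_m$ that contains the $|k|/8$-neighborhood of $m$ and lies in its $|k|/4$-neighborhood. If $\nu(\Lambda_0)=0$, then \eqref{eq:Ppsi} makes $\psi_0$ and $\psi_1$ exponentially small in $|k|$. So $\nu(\Lambda_0)\ge1$ for large $|k|$.

Suppose that also $\nu(\Lambda_k)\ge1$. By Lemma~\ref{lem:good}(c), the kernel vectors at the two zeros satisfy $\|(H(\theta)-x)u_i\|\le Cr$. They have disjoint supports. This contradicts Theorem~\ref{thm:nodouble} with $n=2|k|$ and $\beta=\sigma/20$. Hence $\nu(\Lambda_k)=0$, and \eqref{eq:Ppsi} gives $|\psi_k|\le e^{-c|k|}$.

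Every spectral energy with $L>0$ has acceleration at least $1$, by Theorem~\ref{thm:avila}. By Lindel\"of's theorem, countably many sets of the form $\{x\in\U\cap\R:\kappa(x)=\kappa(E_*)\}$ cover all such energies. So Corollary~\ref{cor:ac} shows that $\NN$ is absolutely continuous on $\{L>0\}$. Proposition~\ref{prop:rigid} shows that, outside an $\NN$-null subset of $\{L>0\}$, every polynomially bounded solution decays exponentially, for every phase.

The spectral measures of $\delta_0$ and $\delta_1$ each average over $\theta$ to $\NN$. For almost every $\theta$ they therefore give no weight to this null set. Shnol's theorem \cite{DF} now yields localization. \qed

\subsection{Three lemmas}
We prove Theorem~\ref{thm:nodouble} by contradiction, along a sequence $n\to\infty$. All objects may depend on $n$, and we pass to subsequences freely. Put $\ell=\lfloor n^{\beta/2}\rfloor$ and $r=\rho_\ell^{1/2}$. From now on good sites, cuts and padding refer to these values.

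A quantity is \emph{polynomial} if it is $O(n^B)$ for some $B$. It is \emph{superpolynomial} if it eventually exceeds $n^B$ for every $B$. It is \emph{null} if its modulus is eventually less than $\exp(-n^B)$ for every $B$. For functions we require this uniformly. Note that $W_\ell$ is superpolynomial.

\begin{lemma}\label{lem:sep}
Let $(\theta_0,E_0)$ be a real center. Along a subsequence there are a polynomial $K$, which may be enlarged at will, and a superpolynomial $S\le W_\ell/4$ with the following property. Let $\Lambda$ be padded, with $[-K,K]\subset\Lambda\subset[-S,S]$. Let $A$ differ from $H_\Lambda(\theta_0)$ by a real diagonal matrix of norm at most $e^{-\ell^{3/2}}$. Then any two eigenvalues of $A$ within $e^{-\ell^{3/2}}$ of $E_0$ differ by at least $e^{-CK}$.
\end{lemma}

\begin{proof}
Use cuts to divide a padded interval containing $[-W_\ell/2,W_\ell/2]$ into blocks of length about $\ell^4$. By Proposition~\ref{prop:local}, at most $2\kappa$ blocks have $\nu>0$. Along a subsequence, the distance of each of these from the origin is either polynomial or superpolynomial. So we can choose $K\ge\ell^5$ and $S$ such that each of them lies either in $[-K/2,K/2]$ or outside $[-2S,2S]$.

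Let $\Lambda=(a,b]$, and let $b'\in[K/2,3K/4]$ be an endpoint of a block. By Proposition~\ref{prop:local}(a), $J=(b',b]$ has $\nu(J)=0$. So \eqref{eq:PG} holds for $G_J(\theta_0,E_0)$ with $P_J=1$. A unit eigenvector $\psi$ of the kind considered satisfies $\|(H_\Lambda(\theta_0)-E_0)\psi\|\le2e^{-\ell^{3/2}}$. Applying $G_J$, we find that the norm of $\psi$ on $(K,b]$ is at most
\[
Ce^{L_*\ell}\bigl(e^{-\ell^{3/2}}+e^{-c_0K/4}\bigr)=o(1).
\]
The same holds on the left. So $\psi$ has mass $1-o(1)$ on $[-K,K]$.

The rest is the argument of \cite[Lemma 4.1]{FSW}. Let $\psi,\psi'$ be two such eigenvectors, with eigenvalues $E\ne E'$. By Green's formula their Wronskian is at most $|E-E'|$ in modulus. Transfer matrices within $[-K,K]$ are bounded by $e^{CK}$, so the initial data of $\psi$ and $\psi'$ at $-K$ have norm at least $e^{-CK}$. If $|E-E'|\le e^{-C'K}$ with $C'$ large, then $\psi'$ is within $o(1)$ of a multiple of $\psi$ on $[-K,K]$. This contradicts orthogonality.
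\end{proof}

The next lemma carries an identity between eigenvalue curves through avoided crossings.

\begin{lemma}\label{lem:cont}
Fix $p$ and a compact interval $I\subset\R$. Let $h_1,\dots,h_p$ be holomorphic and uniformly bounded on the $\omega$-neighborhood of $I$, where $\log(1/\omega)$ is polynomial. Suppose that their elementary symmetric functions extend to uniformly bounded holomorphic functions on a fixed neighborhood of $I$. If $h_1$ is null on a subset of $I$ whose measure is bounded below, then $h_1$ is null on $I$.
\end{lemma}

\begin{proof}
We may assume that $|h_i|\le1/2$. Suppose that $\sup_I|h_1|\ge\exp(-n^B)$ along a subsequence. Write $\prod_i(Y-h_i)=\sum_ke_kY^k$, and let $j$ be the least index such that $e_j$ is not null on $I$. By (F1) there is a null $\delta>0$ such that, at each point of $I$, at least $j$ of the $|h_i|$ are at most $\delta$. We may also assume that $|h_1|\le\delta$ on the given subset.

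Divide $I$ into equal intervals $J$ of length about $\omega/10$, and put $\mu(J)=-\log\sup_J|h_1|$. By (F2), the values of $\mu$ on adjacent intervals agree up to a constant factor. Also by (F2), $\mu\ge c\log(1/\delta)$ on some interval. On another interval $\mu\le n^B$. So there is an interval $J$ on which $\mu$ is comparable to $(\log(1/\delta))^{1/2}$.

On this interval $h_1$ is null. But (F2) shows that $|h_1|\ge e^{-C\mu}>\delta$ on at least half of $J$. On that half, $j+1$ of the $h_i$ are null, and hence so is $e_j$. Apply (F2) to $e_j$ on finitely many disks of fixed size. Since $\log(1/\omega)$ is polynomial, $e_j$ is null on $I$. This is a contradiction.
\end{proof}

The last lemma is elementary geometry.

\begin{lemma}\label{lem:lines}
Consider finitely many affine functions on $\R$ with nonzero slopes, repetitions allowed. Let $\lambda_1\le\dots\le\lambda_q$ be their values in increasing order. Suppose that
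\begin{equation}\label{eq:UC}
\lambda_b(\zeta+\delta)=\lambda_a(\zeta)\ \text{ on an open interval}\quad\Longrightarrow\quad\lambda_b(\zeta+\delta)=\lambda_a(\zeta)\ \text{ on }\R
\end{equation}
for all $a,b$ and all $\delta\in\R$. Then the family cannot contain both two distinct parallel lines and a line whose slope has the opposite sign.
\end{lemma}

\begin{proof}
By symmetry, suppose that the parallel lines are increasing. Choose two distinct lines of this slope with no third one between them. Near $-\infty$ they are $\lambda_a$ and $\lambda_{a+1}$ for some $a$. By \eqref{eq:UC}, $\lambda_{a+1}=\lambda_a(\cdot+\delta)$ on $\R$, with $\delta>0$. In particular $\lambda_a(\cdot+\delta)\ge\lambda_a$. So $\lambda_a$ and $\lambda_{a+1}$ tend to $\pm\infty$ at $\pm\infty$.

Suppose that $\lambda_a$ decreases on some interval. Then so does its translate $\lambda_{a+1}$, and the family contains two distinct parallel decreasing lines. By the same reasoning, some $\lambda_{a'}$ tends to $\mp\infty$ at $\pm\infty$. This is impossible, because $\lambda_a-\lambda_{a'}$ does not change sign.

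So $\lambda_a$ is strictly increasing, and $\lambda_{a+1}>\lambda_a$ everywhere. A decreasing line must then pass strictly between $\lambda_a$ and $\lambda_{a+1}$ at some point. No line of the family can do so.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nodouble}}
Suppose that $\theta,u_1,u_2$ exist along a sequence $n\to\infty$. We construct a family of lines that violates Lemma~\ref{lem:lines}.

\medskip
\emph{Step 1: two close branches.} Let $K_1\ge n$ be the polynomial given by Lemma~\ref{lem:sep} for the center $(\theta,x)$. Put
\[
s=\lceil K_1^{3/\sigma}\rceil,\qquad d=d_{5s},\qquad R=s^{-\tau-2}R_{5s}.
\]
Call $\Lambda=(a,b]$ \emph{firm at $z$} if $[-s,s]\subset\Lambda\subset[-2s,2s]$ and
\[
\dist(z+m\alpha,Z_\ell(x))>s^{-\tau-1}\qquad\text{for all $m$ within $s^{1/2}$ of $a$ or $b$.}
\]
By \eqref{eq:DC}, this inequality fails for at most $C\ell$ sites in $[-3s,3s]$. So firm intervals exist.

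By a \emph{branch of $\Lambda$} we mean a branch at scale $|\Lambda|$, translated so that it is a zero of $\tilde D_\Lambda$. By (B1), these branches and the branches at scale $\ell$ vary by less than $s^{-\tau-2}$ on $\D(x,2R)$. So an interval that is firm at $z$ is $s^{1/2}$-padded for every center $(z',E)$ with $|z'-z|\le2s^{-\tau-2}$ and $|E-x|\le R$.

Let $\Lambda$ be firm at $z$. Let $\phi$ be a branch of $\Lambda$ with $|\phi(E')-z|\le2r$ for some $E'$ with $|E'-x|\le R$. Apply Lemma~\ref{lem:good}(c) to the kernel vector of $\tilde H_\Lambda(\phi(E))-E$. For every $E\in[x-R,x+R]$ we obtain a unit vector $u$, supported in $[-2s,2s]$, with
\begin{equation}\label{eq:quasi}
\|(H(\phi(E))-E)u\|\le e^{-cs^{1/2}}.
\end{equation}

Now let $\Lambda_1$ be firm at $\theta$. The vectors $u_1,u_2$ show that $\tilde H_{\Lambda_1}(\theta)$ has two eigenvalues $x_1\ne x_2$ within $2e^{-\ell^2}$ of $x$. By Lemma~\ref{lem:sep}, $|x_1-x_2|\ge e^{-CK_1}$. Let $\phi_1,\phi_2$ be the branches of $\Lambda_1$ with $\phi_i(x_i)=\theta$. They are real, and both satisfy \eqref{eq:quasi}. Since $(\phi_1-\phi_2)(x_2)=\phi_1(x_2)-\phi_1(x_1)$, properties (B1) and (B2) give
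\[
c|x_1-x_2|\le|(\phi_1-\phi_2)(x_2)|\le C|x_1-x_2|/d.
\]
In particular the two branches are distinct. So $\phi_1-\phi_2$ is bounded and zero-free on $\D(x,d)$. By Harnack's inequality,
\begin{equation}\label{eq:offset}
e^{-CK_1}\le|\phi_1-\phi_2|\le e^{-\ell^2/2}\qquad\text{on }\D(x,2R).
\end{equation}

\medskip
\emph{Step 2: a branch of opposite slope.} By Lemma~\ref{lem:slope} there is $j$ with $t_j\phi_1'(x)<0$. Put $E'=x+iR$. There is a nonzero bounded solution $\psi$ with energy $E'$ at some phase $z$ with $\Im z=\gamma_j(E')$. After a shift, $|\psi_0|\ge\frac12\|\psi\|_\infty$.

Let $\Lambda_3$ be firm at $z$, and use the center $(z,E')$. By \eqref{eq:Ppsi}, $\nu(\Lambda_3)\ge1$. On $\partial\mathcal D$ we have $\|G_{\Lambda_3}\|\le Ce^{L_*\ell}$, while $\|\tilde H_{\Lambda_3}-H_{\Lambda_3}\|\le e^{-cs^2}$. By homotopy, $\tilde D_{\Lambda_3}(\cdot,E')$ also has a zero in $\mathcal D$. So $\Lambda_3$ has a branch $\phi_3$ with $|\phi_3(E')-z|\le2r$. Then $\Im\phi_3(E')=(t_j+o(1))R$. By (B2) and (B1), $\phi_3$ is real and $\phi_3'(x)=t_j+o(1)$. It satisfies \eqref{eq:quasi}.

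The derivatives of $\phi_1$ and $\phi_3$ have opposite signs. By (B2), $\phi_1-\phi_3$ maps $[x-R/2,x+R/2]$ onto an interval of length at least $cR$. By \eqref{eq:DC} there are an integer $k$ of polynomial size and a point $E_c\in[x-R/2,x+R/2]$ such that $\phi_1(E_c)=\phi_3(E_c)-k\alpha$ modulo $1$. Replace $\phi_3$ by $\phi_3-k\alpha$, plus a suitable integer. This translates the supports in \eqref{eq:quasi} by $k$. Put
\[
\theta_c=\phi_1(E_c)=\phi_3(E_c),\qquad \Delta=|\phi_1(E_c)-\phi_2(E_c)|.
\]
By \eqref{eq:offset} and $s^\sigma\ge K_1^3$, for every fixed $c>0$,
\begin{equation}\label{eq:Delta}
e^{-cs^{1/2}}+e^{-cs^\sigma}=o(\Delta),\qquad \Delta\le e^{-\ell^2/2}.
\end{equation}
Also, a null quantity divided by $\Delta$ is null.

\medskip
\emph{Step 3: magnification.} Apply Lemma~\ref{lem:sep} to the center $(\theta_c,E_c)$, with $K>|k|+2s$. Choose an $S^{1/2}$-padded interval $\Lambda$ with $[-S/2,S/2]\subset\Lambda\subset[-S,S]$.

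Let $|E-E_c|\le e^{-\ell^{3/2}}$. By a Neumann series, $D_\Lambda(\cdot,E)$ has no zero on $\partial\mathcal D$. So its zeros in $\mathcal D$ are the roots of a monic polynomial $P(\cdot,E)$ of degree at most $2\kappa$, with coefficients holomorphic in $E$. By (B1), the sites within $S^{1/2}$ of the ends of $\Lambda$ remain good for $z\in\mathcal D$. Since $S^{1/2}$ is superpolynomial, Lemma~\ref{lem:good}(c) and Corollary~\ref{cor:corner}(a) show that
\begin{equation}\label{eq:null}
\text{the imaginary part of each root of $P(\cdot,E)$ is at null distance from some $\gamma_j(E)$.}
\end{equation}

Put $p(\zeta,w)=P(\theta_c+\Delta\zeta,E_c+\Delta w)$. For bounded $w$, every root $\zeta$ of $p(\cdot,w)$ satisfies
\begin{equation}\label{eq:Im}
\min_j|\Im\zeta-t_j\Im w|=o(1).
\end{equation}
For $\Im E\ge\rho_s^{1/2}$ this follows from \eqref{eq:null} and Lemma~\ref{lem:slope}(a) at scale $s$. For $0\le\Im E<\rho_s^{1/2}$ use in addition Corollary~\ref{cor:corner}(b) and \eqref{eq:Delta}. For $\Im E<0$ use complex conjugation.

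We claim that the functions $p/p(i,0)$ form a normal family on $\C^2$. Given $M$, choose $Y$ so that all roots satisfy $|\Im\zeta|\le Y-1$ when $|w|\le2M$. Then $\arg p(iY,w)$ is a harmonic function with values in $[0,2\kappa\pi]$. Hence $|p(iY,w)/p(iY,0)|$ is bounded above and below for $|w|\le M$. Comparing linear factors, we see that $|p(\zeta,w)/p(iY,w)|\le(1+|\zeta-iY|)^{2\kappa}$, and that $|p(iY,0)/p(i,0)|$ is bounded above and below. This proves the claim.

Let $F$ be a limit. It is entire, it is a polynomial in $\zeta$, and $F(\cdot,w)\not\equiv0$ for every $w$. Near a typical point of the upper half-plane its roots are holomorphic in $w$. By \eqref{eq:Im}, each of them has imaginary part $t_j\Im w$ for some $j$, and so it is affine. By analytic continuation,
\[
F(\zeta,w)=U(w)\prod_{m=1}^q(\zeta-v_mw-b_m),\qquad v_m\in\{t_1,\dots,t_{2\kappa}\},\quad b_m\in\R,
\]
where $U$ has no zeros. This is our family of lines. Let $\lambda_1\le\dots\le\lambda_q$ be the ordered values of the functions $(\zeta-b_m)/v_m$.

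For real $E$ within $O(\Delta)$ of $E_c$ and $i=1,2,3$, the matrix $H_\Lambda(\phi_i(E))$ has an eigenvalue within $o(\Delta)$ of $E$, by \eqref{eq:quasi} and \eqref{eq:Delta}. So $F$ vanishes on the limits of the three magnified curves. By (B1), these curves are
\[
\zeta=\phi_1'(E_c)w+o(1),\qquad \zeta=\phi_2'(E_c)w\pm1+o(1),\qquad \zeta=\phi_3'(E_c)w+o(1).
\]
The slope $\phi_1'(E_c)$ stays bounded, since otherwise $F(\cdot,0)\equiv0$. By \eqref{eq:offset} and Cauchy's estimate, $\phi_1'(E_c)-\phi_2'(E_c)\to0$. So the family contains two distinct parallel lines, and a line whose slope has the opposite sign. It remains to prove \eqref{eq:UC}.

\medskip
\emph{Step 4: continuation of translation identities.} Suppose that $\lambda_b(\zeta+\delta)=\lambda_a(\zeta)$ on an open interval. Fix $M>|\delta|+1$ such that $[-M,M]$ contains this interval, which we may take to be bounded.

By Hurwitz's theorem there is $M'$ such that, for complex $|\zeta|\le3M$, the function $p(\zeta,\cdot)$ has exactly $q$ zeros in $|w|<M'$ and none on the boundary. Their symmetric functions are bounded and holomorphic in $\zeta$. For real $\zeta$ these zeros are magnified eigenvalues $\lambda_1^{(n)}(\zeta)<\dots<\lambda_q^{(n)}(\zeta)$ of $H_\Lambda(\theta_c+\Delta\zeta)$. They are uniformly Lipschitz and converge uniformly to $\lambda_1,\dots,\lambda_q$.

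By Lemma~\ref{lem:sep}, each of these eigenvalues is at distance at least $e^{-CK}$ from the rest of the spectrum. So each $\lambda_m^{(n)}$ extends holomorphically to the $\omega$-neighborhood of $[-2M,2M]$, with $\omega=e^{-2CK}$. There it remains one of the $q$ zeros.

Shrink the interval so that both sides of the identity follow lines with the same $v_m=t$. Choose a small fixed disk $\mathcal B$ in the $w$-plane, whose real diameter lies in the range of $\lambda_a$ on this interval. We may assume that on $\overline{\mathcal B}$ the roots of $F$ with $v_m=t$ are distinct from its other roots. The corresponding roots of $p(\cdot,w)$ form a cluster. Subtract their mean, and let $\Pi_w$ be the monic polynomial with the resulting roots. Its coefficients are bounded and holomorphic on $\mathcal B$.

Let $w$ lie in a fixed disk compactly contained in the upper half of $\mathcal B$. The roots in the cluster have $\Im\zeta=t\Im w+o(1)$. So by Lemma~\ref{lem:slope}(a), the corners attached to them in \eqref{eq:null} have $t_j=t$. By \eqref{eq:Delta}, the rigidity estimate \eqref{eq:rigid} applies at $E=E_c+\Delta w$. It shows that these corners agree up to a null error. Hence the coefficients of $\Pi_w$ have null imaginary parts on this disk, and null derivatives on a smaller one. By the three circles theorem, they are constant up to a null error on the concentric disk $\frac12\mathcal B$. By (F1), for $w\in\frac12\mathcal B$, every difference of two roots in the cluster is at null distance from one of at most $q^2$ numbers that do not depend on $w$.

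For real $w\in\frac12\mathcal B$, the intermediate value theorem gives real roots $\zeta',\zeta''$ in the cluster with
\[
\lambda_a^{(n)}(\zeta')=w=\lambda_b^{(n)}(\zeta''),\qquad \zeta''-\zeta'=\delta+o(1).
\]
By the pigeonhole principle there are real numbers $\delta_n\to\delta$ such that $\zeta''-\zeta'-\delta_n$ is null for a set of $w$ whose outer measure is bounded below. The functions $\lambda_m^{(n)}$ are uniformly Lipschitz. It follows that
\[
\lambda_b^{(n)}(\zeta+\delta_n)-\lambda_a^{(n)}(\zeta)
\]
is null on a set of $\zeta$ whose measure is bounded below.

Apply Lemma~\ref{lem:cont} on $[-M,M]$ to the $q^2$ functions $\lambda_m^{(n)}(\cdot+\delta_n)-\lambda_{m'}^{(n)}$. It shows that the displayed difference is null on all of $[-M,M]$. Let $n\to\infty$, and then $M\to\infty$. This proves \eqref{eq:UC}, and Lemma~\ref{lem:lines} gives the desired contradiction. \qed

\providecommand{\cites}{\cite}
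\end{document}
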